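\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\newcommand\F{\mathcal{F}}
\newcommand\Sch{\mathcal{S}}

\title{Edge-orderings of complete graphs with\\ no increasing path of linear length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph $G$, let $f(G)$ be the largest $\ell$ such that every linear ordering of the edges of $G$ admits a path of length $\ell$ whose edges appear in increasing order. Chv\'atal and Koml\'os asked for the value of $f(K_n)$ in 1971, and the prevailing conjecture has been that it is linear in $n$. We disprove this conjecture by showing that $f(K_n) \leq (16 + o(1)) n/\log_2 n$. This improves the bound $(1/2 + o(1))n$ of Calderbank, Chung and Sturtevant (1984). In the orderings we construct, the edges of any increasing trail can even be covered by $O(n/\log n)$ vertices. We also prove that this stronger assertion is optimal up to one logarithmic factor.
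\end{abstract}

\section{Introduction}

A well-known theorem of Graham and Kleitman~\cite{GK} states that, however the edges of $K_n$ are linearly ordered, one can walk along $n-1$ of them in increasing order. This is best possible for every $n \notin \{3,5\}$. The walk may, however, return to the same vertex many times.

An {\sl edge-ordering} of a graph $G$ is a linear order $\prec$ on $E(G)$. An {\sl increasing trail} of length $\ell \geq 0$ is a sequence of vertices $v_0 v_1 \ldots v_\ell$ such that $v_0 v_1 \prec v_1 v_2 \prec \cdots \prec v_{\ell-1} v_\ell$ are edges of $G$. It is an {\sl increasing path} if its vertices are distinct. The {\sl altitude} $f(G)$ is the largest $\ell$ such that every edge-ordering of $G$ admits an increasing path of length $\ell$.

The problem of estimating $f(K_n)$ was posed by Chv\'atal and Koml\'os~\cite{CK} in 1971. Graham and Kleitman~\cite{GK} proved that $f(K_n) = \Omega(\sqrt{n})$. Milans~\cite{Milans} raised this to $\Omega((n/\log n)^{2/3})$,\footnote{Throughout, $\log$ denotes the logarithm to base $2$.} and Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran and Wagner~\cite{BKPSTW} raised it further to $n/2^{O(\sqrt{\log n \log \log n})}$. In the other direction, the upper bound $3n/4$ of~\cite{GK} was lowered several times, most recently by Calderbank, Chung and Sturtevant~\cite{CCS}, who proved in 1984 that $f(K_n) \leq (1/2 + o(1))n$. To the best of our knowledge, their bound has not been improved since. Random orderings do no better: following Lavrov and Loh~\cite{LL}, Martinsson~\cite{Mar} proved that almost every edge-ordering of $K_n$ admits an increasing Hamilton path. The prevailing conjecture, as recorded in~\cite{BKPSTW}, is that $f(K_n) = \Omega(n)$.

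Our main result shows that this conjecture is false.

\begin{theorem} \label{th::main}
There is an edge-ordering of $K_n$ in which every increasing path has length at most $(16 + o(1)) n/\log n$. In particular, $f(K_n) = o(n)$.
\end{theorem}

We obtain Theorem~\ref{th::main} from a statement about all increasing trails. A set of vertices {\sl covers} a trail if it contains an endpoint of each of its edges. Let $g(G)$ be the least $t$ for which $G$ has an edge-ordering in which each increasing trail is covered by some set of at most $t$ vertices. A vertex lies on at most two edges of a path, and so
\begin{equation} \label{eq::fg}
f(G) \leq 2 g(G).
\end{equation}
We determine $g(K_n)$ up to a logarithmic factor.

\begin{theorem} \label{th::cover}
As $n \to \infty$,
$$
\left(\frac{1}{80} - o(1) \right) \frac{n}{\log^2 n} \leq g(K_n) \leq (8 + o(1)) \frac{n}{\log n}.
$$
\end{theorem}

The upper bound rests on the {\sl randomness shift} which Aigner-Horev and Hefetz~\cite{AH}, following Krivelevich, Kwan and Sudakov~\cite{KKS}, used to find rainbow Hamilton cycles in randomly perturbed graphs. They apply a random permutation to a long rainbow path. The path then meets all the relevant neighbourhoods of a fixed graph as often as a random path would, and these meetings supply their absorbers. We use the same device to create obstructions. Randomly relabelling the later half of an ordering forces the later part of a trail to run into its earlier part, and we do this at about $\log n$ scales. There are too many trails for the required union bound, so we apply it to a much smaller family of covers.

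\begin{remark}
The order of magnitude of $f(K_n)$ remains open. It would be interesting to know whether $f(K_n) \geq n/(\log n)^C$ holds for some constant $C$. The lower bound in Theorem~\ref{th::cover} does not imply this, but it shows that~\eqref{eq::fg} cannot yield an upper bound of smaller order than $n/\log^2 n$.
\end{remark}

\section{Covering increasing trails in complete bipartite graphs}

\subsection{Randomness shift}

The following lemma is the only use of randomness in the proof of Theorem~\ref{th::main}. It says that, after one of two small set families is relabelled, every member of the first overlaps every member of the second almost as much as random sets would.

\begin{lemma} \label{lem::shift}
Let $S$ be a set of size $M$ and let $\delta > 0$. If $\mathcal{X}$ and $\mathcal{Y}$ are families of subsets of $S$ with $|\mathcal{X}| |\mathcal{Y}| < e^{2 \delta^2 M}$, then there is a permutation $\pi$ of $S$ such that
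$$
|X \cup \pi(Y)| \leq |X| + |Y| - \frac{|X| |Y|}{M} + \delta M
$$
holds for every $X \in \mathcal{X}$ and every $Y \in \mathcal{Y}$.
\end{lemma}

\begin{proof}
Choose $\pi$ uniformly at random, and fix $X \in \mathcal{X}$ and $Y \in \mathcal{Y}$. We may assume that $Y \neq \emptyset$. The set $\pi(Y)$ is a uniformly random subset of $S$ of size $|Y|$, so $|X \cap \pi(Y)|$ is hypergeometric with mean $|X||Y|/M$. Hoeffding's inequality for sampling without replacement~\cite{Hoe} gives
$$
\mathbb{P} \left( |X \cap \pi(Y)| \leq \frac{|X||Y|}{M} - \delta M \right) \leq e^{-2 (\delta M)^2/|Y|} \leq e^{-2 \delta^2 M}.
$$
By a union bound, some $\pi$ avoids this event for all pairs $(X,Y)$.
\end{proof}

\subsection{Doubling an ordering}

In this section we construct orderings of complete bipartite graphs recursively, together with a short list of potential covers. The main result of the section is Proposition~\ref{prop::scheme} below.

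A {\sl scheme} $\Sch$ of order $M$ consists of two disjoint sets $A$ and $B$ of size $M$, an edge-ordering of the complete bipartite graph between them, and a family $\F$ of subsets of $A \cup B$ with $A, B \in \F$. A {\sl copy} of $\Sch$ on a pair $(A', B')$ is obtained by transporting the ordering and the family along bijections $A \to A'$ and $B \to B'$.

\medskip
\noindent
{\bf Doubling.} Let $\Sch$ be a scheme of order $M$ with family $\F$. Take four pairwise disjoint sets $A_1, A_2, B_1, B_2$ of size $M$, which we call {\sl parts}, and put $A' = A_1 \cup A_2$ and $B' = B_1 \cup B_2$. For all $s,t \in \{1,2\}$, place a copy $\Sch_{st}$ of $\Sch$ on $(A_s, B_t)$, and let $\F_{st}$ be its family. The copies $\Sch_{11}$ and $\Sch_{22}$ are {\sl early}, and the copies $\Sch_{12}$ and $\Sch_{21}$ are {\sl late}. Order the edges between $A'$ and $B'$ by listing those of $\Sch_{11}$, $\Sch_{22}$, $\Sch_{12}$ and $\Sch_{21}$ in turn, each copy in its own order. Finally, set
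$$
\F' = \{A', B'\} \cup \{Z_1 \cup Z_2 : Z_1 \in \F_{11} \cup \F_{22}, \; Z_2 \in \F_{12} \cup \F_{21}\}.
$$
The resulting scheme of order $2M$ is called a {\sl double} of $\Sch$. It depends on the bijections used to place the four copies, but it always has the following properties.
\begin{itemize}
\item [(P1)] $|\F'| \leq 5 |\F|^2$.

\item [(P2)] Every part belongs to exactly one early copy and to exactly one late copy.

\item [(P3)] Every increasing trail can be cut at one of its vertices $z$ into an increasing trail of the early copy containing $z$, followed by an increasing trail of the late copy containing $z$. Either piece may have length zero.
\end{itemize}

Property (P1) holds since $|\F'| \leq 2 + 4|\F|^2$ and $|\F| \geq 2$, and Property (P2) is clear. For Property (P3), let $v_0 \ldots v_\ell$ be an increasing trail, suppose that exactly $i$ of its edges lie in early copies, and put $z = v_i$. Early edges precede late ones, so these are the first $i$ edges. The two early copies are vertex-disjoint, and hence $v_0 \ldots v_i$ lies in the one containing $z$. For the same reason, $v_i \ldots v_\ell$ lies in the late copy containing $z$.

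We choose the bijections by means of the randomness shift.

\begin{lemma} \label{lem::double}
Let $\delta > 0$ and let $\Sch$ be a scheme of order $M$ whose family satisfies $|\F| < e^{\delta^2 M}$. Then $\Sch$ has a double with the following additional property.
\begin{itemize}
\item [{\rm (P4)}] Let $S$ be a part, and let $Z_1$ and $Z_2$ be members of the families of the early and the late copy containing $S$, respectively. Then, with $x_i = |Z_i \cap S|/M$,
$$
|(Z_1 \cup Z_2) \cap S| \leq (x_1 + x_2 - x_1 x_2 + \delta) M.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Start with an arbitrary double of $\Sch$. For a part $S$, let $\mathcal{X}_S$ consist of the sets $Z \cap S$, where $Z$ ranges over the family of the early copy containing $S$. Define $\mathcal{Y}_S$ in the same way from the late copy containing $S$. Since $|\mathcal{X}_S| |\mathcal{Y}_S| \leq |\F|^2 < e^{2 \delta^2 M}$, Lemma~\ref{lem::shift} provides a permutation $\pi_S$ of $S$ for these two families. Relabel the vertices of $S$ by $\pi_S$ in the late copy containing $S$, and in that copy only. Now (P4) holds for $S$. This operation does not alter $\mathcal{X}_{S'}$ or $\mathcal{Y}_{S'}$ for any other part $S'$, so we may perform it for each of the four parts in turn.
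\end{proof}

At each doubling, a trail has to keep either its part in $A'$ or its part in $B'$. By (P4), the cover becomes sparser on the side that is kept, and it becomes no denser on the other side. The parameters $a$ and $b$ in the next statement count the doublings that are needed on each side.

\begin{proposition} \label{prop::scheme}
Let $k$ and $m \geq (k+2)^6$ be positive integers. For every $0 \leq j \leq k$ there is a scheme of order $M = 2^j m$, with sides $A, B$ and family $\F$, such that the following hold.
\begin{itemize}
\item [{\rm (i)}] $5 |\F| \leq 10^{2^j}$.

\item [{\rm (ii)}] For every increasing trail $W$ and all integers $a, b \geq 0$ with $a + b \leq j + 1$, some $Z \in \F$ covers $W$ and satisfies
$$
|Z \cap A| \leq \frac{2M}{a+2} \qquad \text{and} \qquad |Z \cap B| \leq \frac{2M}{b+2}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
In any scheme, the conclusion of (ii) holds with $Z = A$ if $a = 0$, and with $Z = B$ if $b = 0$. Hence, for $j = 0$ we may take any edge-ordering of $K_{m,m}$ together with $\F = \{A, B\}$.

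Suppose that $j < k$ and that $\Sch$ is a scheme of order $M = 2^j m$ satisfying (i) and (ii). Set $\delta = 2/(k+2)^3$. Then $\delta^2 M \geq 4 \cdot 2^j$, and so $|\F| < 10^{2^j} < e^{\delta^2 M}$. Let $\Sch'$ be the double of $\Sch$ given by Lemma~\ref{lem::double}, with sides $A', B'$ and family $\F'$. Property (P1) gives $5|\F'| \leq (5|\F|)^2 \leq 10^{2^{j+1}}$, which is (i) for $\Sch'$.

To verify (ii), fix an increasing trail $W$ of $\Sch'$ and integers $a, b$ with $a + b \leq j + 2$. By the first sentence of the proof we may assume that $a, b \geq 1$; in particular, $a, b \leq k$. Cut $W$ at a vertex $z$ as in (P3), and denote the early and late pieces by $W_1$ and $W_2$. Let $S$ be the part containing $z$. We treat the case $S \subseteq A'$. The case $S \subseteq B'$ is obtained by exchanging the roles of the two sides, and those of $a$ and $b$.

Apply (ii) with the pair $(a-1, b)$ to $W_1$ and to $W_2$, each in its own copy of $\Sch$. This yields sets $Z_1$ and $Z_2$, from the families of these two copies, such that $Z_i$ covers $W_i$ and
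$$
x_i := \frac{|Z_i \cap S|}{M} \leq \frac{2}{a+1}, \qquad |Z_i \cap B'| \leq \frac{2M}{b+2}.
$$
The set $Z = Z_1 \cup Z_2$ belongs to $\F'$, covers $W$, and satisfies
$$
|Z \cap B'| \leq \frac{2 \cdot 2M}{b+2}.
$$
Both copies meet $A'$ precisely in $S$, so $Z \cap A' = Z \cap S$. The function $x_1 + x_2 - x_1 x_2 = 1 - (1 - x_1)(1 - x_2)$ is non-decreasing in each variable on $[0,1]^2$, and $2/(a+1) \leq 1$. Therefore (P4) gives
$$
\frac{|Z \cap A'|}{M} \leq \frac{4}{a+1} - \frac{4}{(a+1)^2} + \delta = \frac{4}{a+2} - \frac{4}{(a+1)^2 (a+2)} + \delta \leq \frac{4}{a+2},
$$
where the last inequality holds since $a \leq k$. Thus $|Z \cap A'| \leq 2 \cdot 2M/(a+2)$. As $\Sch'$ has order $2M$, this proves (ii).
\end{proof}

Restricting an ordering to a subgraph creates no new increasing trails, so $g(H) \leq g(G)$ whenever $H \subseteq G$. This lets us pass to sides of arbitrary size.

\begin{corollary} \label{cor::bipartite}
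$g(K_{N,N}) \leq (8 + o(1)) N/\log N$.
\end{corollary}

\begin{proof}
Let $k$ be the largest integer with $2^k (k+2)^6 \leq N$, and note that $k = (1 - o(1)) \log N$. Put $m = \lceil N/2^k \rceil$ and $M = 2^k m$. Then $m \geq (k+2)^6$ and $N \leq M \leq N + 2^k = (1 + o(1)) N$. Proposition~\ref{prop::scheme}, applied with $j = k$ and $a = b = \lceil k/2 \rceil$, yields
$$
g(K_{N,N}) \leq g(K_{M,M}) \leq \frac{4M}{k/2 + 2} \leq (8 + o(1)) \frac{N}{\log N}. \qedhere
$$
\end{proof}

\begin{remark}
If one starts from a single edge and never relabels, then repeated doubling is essentially the bipartite form of the ordering by binary sums used in~\cite{CCS}. The relabelling is what produces the term $-x_1 x_2$ in {\rm (P4)}. Up to the error $\delta$, it turns the density $x$ into $x - x^2/2$, and iterating this map $a$ times gives a density of $O(1/a)$.
\end{remark}

\section{Increasing paths in complete graphs}

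In this section we prove Theorem~\ref{th::main} and the upper bound in Theorem~\ref{th::cover}. By~\eqref{eq::fg}, the former follows from the latter.

\begin{proof} [Proof of the upper bound in Theorem~\ref{th::cover}]
We first show that, for every positive integer $N$,
\begin{equation} \label{eq::halve}
g(K_{2N}) \leq g(K_N) + g(K_{N,N}).
\end{equation}
Split the vertices of $K_{2N}$ into two halves of size $N$. List the edges inside the first half, then those inside the second half, and then those between the halves. Within each of these three groups, use an ordering which attains the corresponding value of $g$. An increasing trail consists of an increasing trail inside one of the halves, followed by an increasing trail between the halves, where either piece may have length zero. Covering the two pieces separately proves~\eqref{eq::halve}.

Put $n_i = \lceil n/2^i \rceil$ and $s = \lceil 2 \log \log n \rceil$. Since $n_{i-1} \leq 2 n_i$, repeated use of~\eqref{eq::halve} gives
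$$
g(K_n) \leq g(K_{n_s}) + \sum_{i=1}^s g(K_{n_i, n_i}).
$$
Here $g(K_{n_s}) \leq n_s = o(n/\log n)$. Moreover, $\log n_i = (1 - o(1)) \log n$ holds uniformly for $1 \leq i \leq s$, and $\sum_{i=1}^s n_i \leq n + s$. By Corollary~\ref{cor::bipartite}, the sum is therefore at most $(8 + o(1)) n/\log n$.
\end{proof}

Any $\ell n/2$ edges on $n$ vertices, ordered arbitrarily, contain an increasing trail of length $\ell$~\cite{GK}. For paths, no bound of the form $O(\ell n)$ is possible.

\begin{corollary} \label{cor::turan}
For every sufficiently large $\ell$ and every $n \geq \ell \log \ell$, there is an edge-ordered graph with $n$ vertices and at least $n \ell \log \ell/100$ edges which has no increasing path of length $\ell$.
\end{corollary}

\begin{proof}
Let $r = \lfloor \ell \log \ell/20 \rfloor$. Theorem~\ref{th::main} gives $f(K_r) \leq (4/5 + o(1)) \ell < \ell$. Take $\lfloor n/r \rfloor$ disjoint copies of $K_r$, each ordered as in that theorem, and leave the remaining vertices isolated. The number of edges is at least $n(r-1)/4 \geq n \ell \log \ell/100$.
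\end{proof}

\section{Increasing trails which are hard to cover}

In this section we prove the lower bound in Theorem~\ref{th::cover}. Covering $t$ pairwise disjoint edges requires $t$ vertices, so it suffices to apply the following result to $K_n$.

\begin{proposition} \label{prop::lower}
Let $G$ be a graph with average degree $d > 0$ and maximum degree $\Delta$. Every edge-ordering of $G$ admits an increasing trail which contains at least $d/(80 (\log \Delta + 2)^2)$ pairwise disjoint edges.
\end{proposition}

Our starting point is Friedgut's proof of the Graham--Kleitman theorem (see~\cite{Win}). There, one token is placed on each vertex, and the tokens at the ends of each edge are exchanged when its turn comes. We exchange tokens only rarely, and we let them rest for periods of all dyadic lengths. The rests are analysed by chaining, as in the proof of the Rademacher--Menshov inequality.

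\medskip
\noindent
{\bf The token process.} Let $K = \lfloor \log \Delta \rfloor + 1$ and $\eps = 1/(20K)$. Every vertex of $G$ has $K+1$ {\sl positions}, namely a {\sl door} and {\sl shelves} numbered $0, \ldots, K-1$. Each position holds one token at all times. The edges are processed in increasing order, and processing an edge $uv$ consists of the following operations, performed with independent coins.
\begin{itemize}
\item [(T1)] With probability $\eps$, exchange the tokens at the doors of $u$ and $v$.

\item [(T2)] For each $w \in \{u,v\}$, suppose that $uv$ is the $s$th edge at $w$. For every $j \geq 0$ such that $2^j$ divides $s$, in increasing order of $j$, exchange the tokens at the door and on shelf $j$ of $w$ with probability $1/2$.
\end{itemize}
Since $s \leq \Delta < 2^K$, all the shelves used in (T2) exist. Each token traces an increasing trail, making one {\sl step} whenever it is moved in (T1). A step is a {\sl return} if it leads to a vertex which the token has left before.

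\begin{proof} [Proof of Proposition~\ref{prop::lower}]
For an edge $ux$, let $\theta(u,x)$ be the probability that, just before $ux$ is processed, the token at the door of $u$ has already left $x$ at some time. We show that these probabilities are small on average.

\begin{claim} \label{cl::returns}
$\sum_{u \in N(x)} \theta(u,x) \leq \deg(x)/4$ holds for every vertex $x$.
\end{claim}

\begin{proof}
Fix a non-isolated vertex $x$ and write $\theta_u = \theta(u,x)$. At any stage of the process, the {\sl value} of a position is the probability that its current token has already left $x$ at some time. The {\sl energy} is the sum of the squares of all values. These quantities are deterministic, and initially they are all zero.

An operation in (T2) replaces two values by their mean. If each of them changes by $\gamma$ in absolute value, then the energy drops by $2\gamma^2$. Operation (T1) on an edge not containing $x$ replaces two values $p$ and $q$ by $(1-\eps)p + \eps q$ and $(1-\eps)q + \eps p$, which does not increase the energy. Finally, consider (T1) on an edge $ux$. The doors of $x$ and $u$ have values $p$ and $\theta_u$, say, and these become $(1-\eps)p + \eps \theta_u$ and $(1-\eps)\theta_u + \eps$. We have
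$$
((1-\eps)p + \eps \theta_u)^2 \leq (1-\eps)p^2 + \eps \theta_u^2
$$
and
$$
((1-\eps)\theta_u + \eps)^2 \leq (1-\eps)\theta_u^2 + 2\eps \theta_u + \eps^2,
$$
so the energy grows by at most $2\eps \theta_u + \eps^2$.

Let $\gamma_j(u)$ be the largest absolute change in the value of shelf $j$ of $u$ during a single operation, or $0$ if that shelf is never used. The energy is never negative, and hence
\begin{equation} \label{eq::energy}
\sum_{u \in N(x)} \sum_{j=0}^{K-1} 2 \gamma_j(u)^2 \leq \sum_{u \in N(x)} (2\eps \theta_u + \eps^2).
\end{equation}

Next, fix $u \in N(x)$ and write $\gamma_j = \gamma_j(u)$. For a multiple $s$ of $2^j$ with $0 < s \leq \deg(u)$, let $h_j(s)$ be the value of shelf $j$ of $u$ after the $s$th edge at $u$ has been processed. Put $h_j(0) = 0$ and $\mu_j = \max_s h_j(s)$, and set $\mu_K = \gamma_K = 0$. By the definition of $\gamma_j$, we have $|h_j(s) - h_j(s - 2^j)| \leq \gamma_j$ for $s > 0$. If $s > 0$ is a multiple of $2^{j+1}$, then the operation on shelf $j+1$ changes the value of the door from $h_j(s)$ to $h_{j+1}(s)$, so that $|h_j(s) - h_{j+1}(s)| \leq \gamma_{j+1}$. For every positive multiple $s$ of $2^j$, one of $s$ and $s - 2^j$ is a multiple of $2^{j+1}$, possibly zero. It follows that
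$$
\mu_j \leq \mu_{j+1} + \gamma_j + \gamma_{j+1}
$$
for every $0 \leq j \leq K-1$, and therefore $\mu_j \leq 2 \sum_{i=0}^{K-1} \gamma_i$. Just before $ux$ is processed, the value of the door of $u$ equals $h_j(s)$ for some $j$ and $s$. Thus, by the Cauchy--Schwarz inequality,
\begin{equation} \label{eq::chain}
\theta_u^2 \leq 4K \sum_{j=0}^{K-1} \gamma_j(u)^2.
\end{equation}

Let $\theta$ be the mean of $\theta_u$ over $u \in N(x)$. By convexity, \eqref{eq::energy} and~\eqref{eq::chain} imply that $\theta^2 \leq 4K\eps \theta + 2K\eps^2$. This forces $\theta \leq 5K\eps = 1/4$.
\end{proof}

Let $n = |V(G)|$. For each ordered pair $(u,x)$ of adjacent vertices, a step from $u$ to $x$ is made with probability $\eps$, and a return from $u$ to $x$ is made with probability $\eps \theta(u,x)$. The expected total number of steps is thus $\eps d n$, and by Claim~\ref{cl::returns} the expected total number of returns is at most $\eps d n/4$. There are $(K+1)n$ tokens. Hence, in some outcome of the process, some token traces an increasing trail $v_0 \ldots v_\ell$ with $r$ returns, where
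$$
\ell - 2r \geq \frac{\eps d}{2(K+1)}.
$$

Call an index $0 \leq i \leq \ell$ {\sl fresh} if $v_i \notin \{v_0, \ldots, v_{i-1}\}$. Exactly $r$ indices are not fresh, so there are at least $\ell - 2r$ indices $1 \leq i \leq \ell$ for which both $i-1$ and $i$ are fresh. At least half of these have the same parity. Distinct fresh indices correspond to distinct vertices, so the corresponding edges $v_{i-1} v_i$ are pairwise disjoint. Their number is at least
$$
\frac{\eps d}{4(K+1)} = \frac{d}{80 K (K+1)} \geq \frac{d}{80 (\log \Delta + 2)^2}. \qedhere
$$
\end{proof}

\end{document}
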